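\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\theoremstyle{definition}
\newtheorem{para}[equation]{}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal{A}}
\newcommand{\hA}{\widehat{\mathcal{A}}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\SG}{\mathfrak{S}}
\newcommand{\Sol}{\mathrm{Sol}}
\newcommand{\Vect}{\mathrm{Vect}}
\newcommand{\Mod}{\text{-}\mathrm{Mod}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Ind}{Ind}
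\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Cmd}{Cmd}
\DeclareMathOperator{\tr}{tr}

\title{Tannaka Theory without Finite Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Joyal and Tierney represent every Grothendieck topos by a groupoid, at the price of replacing spaces by locales. Deligne represents a tensor category by a groupoid only when its objects have finite rank. We show that the rank condition can be removed at a similar price: commutative rings are replaced by commutative \emph{solid} rings, in which certain infinite sums converge.

In characteristic zero, every idempotent complete rigid symmetric linear category is the category of representations of an affine solid groupoid. For a pre-Tannakian category the fiber functor can be taken exact and the groupoid transitive. This includes super vector spaces and all categories of superexponential growth. Over a perfect field of characteristic $p$, a pre-Tannakian category has such a fiber functor if and only if its Frobenius twist is an exact tensor functor. In characteristic zero we also construct faithful tensor functors over any linear cosmos containing a tensor of infinite rank, for instance over complete bornological spaces.
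\end{abstract}

\noindent\textbf{Introduction}

\medskip
\noindent\textbf{Galois context.}
The theorem of Joyal and Tierney \cite{JT} has a recognition half and an existence half. The first says that an open surjection from a locale presents a topos by a localic groupoid. The second says that such a surjection \emph{always exists}. It is obtained by adjoining a generic partial enumeration of a generating object, which thereby becomes a subquotient of $\NN$. Nothing collapses in this process, because a finite condition on the enumeration leaves infinitely many indices unused.

\medskip
\noindent\textbf{Tannakian context.}
Deligne's theory \cite{De1} has the same two halves. A fiber functor over a non-zero commutative ring presents a tensor category by a transitive affine groupoid \cite[1.12]{De1}. But here existence is conditional: in characteristic zero every object must be killed by some exterior power \cite[7.1]{De1}.

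Later existence theorems weaken this condition by changing the symmetry of the target. Categories of moderate growth fiber over super vector spaces in characteristic zero \cite{De2}, and over $\mathrm{Ver}_p$ in characteristic $p$ if they are Frobenius exact \cite{CEO}. The higher Verlinde categories \cite{BEO} have recently been shown to suffice for finite tensor categories \cite{CF,OA}. None of these theorems applies to the categories of superexponential growth, such as Deligne's $\Rep(S_t)$ and $\Rep(GL_t)$ \cite{De3} or those of Harman and Snowden \cite{HS}.

\medskip
\noindent\textbf{Tannakian context over $\V$.}
The Tannakian coend $L=\End^\vee(T)$ and the lifting of $T$ to $L$-comodules make sense over any cosmos $\V$. Sch\"appi \cite{Sch} proves recognition theorems when $\V$ is generated by dualizable objects. Dubuc and Szyld \cite{DS} show that the recognition half of the Joyal--Tierney theorem is a Tannakian theorem over sup-lattices. They point out that recognition theorems over essentially new cosmoi are lacking, and that the analogy between Galois theory and \emph{linear} Tannaka theory has not allowed any result to pass from one to the other.

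\medskip
\noindent\textbf{From one theory to the other.}
In this paper we carry the existence half of the Joyal--Tierney theorem over to the linear side. The set $\NN$ becomes the topological vector space $P=k^\NN$. An enumeration of an object $X$ becomes a convergent series $\mathrm{id}_X=\sum_n u_nv_n$ of operators of rank one, which makes $X$ a retract of $P$. The natural place for such series is the cosmos $\Sol$ of solid vector spaces (\ref{solid}). It is built from ordinary topological vector spaces and has no sign rule. We prove the following (Theorems \ref{thm:additive}, \ref{thm:recognition} and \ref{thm:existence}).

\medskip
\emph{In characteristic zero, the representation categories of affine solid groupoids are exactly the essentially small, additive, idempotent complete, rigid symmetric linear categories.}

\medskip
\emph{A pre-Tannakian category over a perfect field $k$ has an exact fiber functor over a non-zero commutative solid algebra if and only if either $\operatorname{char}k=0$, or its Frobenius twist is an exact tensor functor. Every such fiber functor identifies the category with the representations of a transitive affine solid groupoid.}

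\medskip
The smallest example shows what happens. Let $\operatorname{char}k=0$. Let $\Lambda_d$ be the space of all, possibly infinite, linear combinations of monomials of degree $d$ in anticommuting variables $u_1,v_1,u_2,v_2,\dots$, and put
\[
B=\Big(\bigoplus_d\Lambda_d\Big)\Big/\Big(\sum_n u_nv_n-1\Big).
\]
Every term $u_nv_n$ has square zero, and yet $B\neq0$. The even part of $B$ is a commutative solid algebra $R$. The odd part is an invertible $R$-module whose symmetry is $-1$. So super vector spaces are Tannakian over $R$.

\medskip
\noindent\textbf{Related work.}
We follow Deligne's plan of adjoining generic sections inside the category \cite[\S7]{De1}, and his argument for transitivity. The new point is that infinitely many sections can be adjoined consistently to an object of any rank. Clausen and Scholze \cite{CS} observed that dualizable modules in analytic geometry need not come from the underlying ring. Our results show that they can realize any rigid category of characteristic zero.

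The proof of Lemma \ref{purity} is modelled on the freeness theorem of Milnor and Moore \cite[4.4]{MM}. Its statement is in the spirit of the principle that forms of large strength behave like independent variables \cite{AH,ESS}. The Frobenius twists of tensor categories, and the use of wreath products to study them, come from Ostrik \cite{Os} and Coulembier \cite{Co}. Coulembier also determined when all exact sequences can be split by a tensor functor \cite[Theorem C]{Co}.

\medskip
\noindent\textbf{The content of the paper.}

\smallskip
\noindent\emph{Notation.}
We fix a field $k$. Categories and functors are $k$-linear, the Frobenius twist and symmetric powers excepted. Algebras are commutative, and a \emph{tensor functor} is a strong symmetric monoidal functor. A \emph{cosmos} is a complete and cocomplete symmetric monoidal closed category. A \emph{rigid category} is an essentially small symmetric monoidal category in which every object has a dual. It is \emph{pre-Tannakian} if it is abelian, $\End(\one)=k$, objects have finite length and hom spaces are finite dimensional. Then $\one$ is simple and the tensor product is exact, also on ind-objects \cite{De1,DM}. We write $S^n$ and $\Gamma^n$ for the coinvariants and invariants of $\SG_n$ on the $n$-th tensor power.

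An \emph{affine groupoid} $G$ in $\V$ is a Hopf algebroid $(R,L)$ in $\V$. We write $\Cmd(L)$ for its comodules, and $\Rep(G)$ for those whose underlying $R$-module is dualizable. We call $G$ \emph{transitive} if $R\ne0$ and $L$ is faithfully flat over $R\otimes R$.

\smallskip
\noindent\emph{Section \ref{sec:solid}} recalls solid vector spaces. \emph{Section \ref{sec:base}} extends the scalars of a rigid category from $k$ to $\V$, and translates fiber functors into algebras.

\smallskip
\noindent\emph{Section \ref{sec:enum}} constructs the algebra of generic enumerations, and shows in characteristic zero that its unit splits. \emph{Section \ref{sec:purity}} shows, in any characteristic, that this algebra is non-zero under a condition on primitive elements. \emph{Section \ref{sec:frob}} reduces that condition to the Frobenius twist.

\smallskip
\noindent\emph{Section \ref{sec:descent}} carries out the descent, and \emph{Section \ref{sec:main}} assembles the main theorems.

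\section{Preliminaries on solid vector spaces}\label{sec:solid}

\begin{definition}
A \emph{tensor of infinite rank} in a non-zero cosmos $\V$ is an arrow $\xi:\one\to P\otimes P'$ for which there are arrows $\lambda_n:P\to\one$ and $\lambda'_n:P'\to\one$, $n\in\NN$, with $(\lambda_m\otimes\lambda'_n)\,\xi=\delta_{mn}$.
\end{definition}

There is none in $\Vect$. In ind-Banach spaces, or in complete bornological spaces, over $\mathbb R$ or $\mathbb C$, one can take $P=P'=\ell^1$ and $\xi=\sum2^{-n}e_n\otimes e_n$.

\begin{para}\label{solid}\textbf{The cosmos $\Sol$.}
Let $\PP$ be the category of the spaces $k^I$, with $I$ finite or countable, and continuous linear maps for the product topology ($k$ is discrete). The continuous dual $Q\mapsto Q^*$ identifies $\PP^{op}$ with the vector spaces of at most countable dimension. So $\PP$ is abelian, its exact sequences split, and it has an exact tensor product $k^I\otimes k^J=k^{I\times J}$. We put
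\[
\Sol=\Fun(\PP^{op},\Vect)=\Ind\PP .
\]
This is a Grothendieck category with an exact tensor product, and the objects of $\PP$ are compact projective generators. It is the countably based version of the ultrasolid modules of \cite{MA}, which for $k=\mathbb Q$ or $\mathbb F_p$ are the solid modules of Clausen and Scholze.

In $\Sol$ we always take $P=P'=k^\NN$ and $\xi=\sum_ne_n\otimes e_n$, a tensor of infinite rank. One may think of $M(k)$ as the underlying space of $M\in\Sol$, and of $M(P)$ as its space of summable sequences. An ordinary vector space $W$ gives the \emph{discrete} object $Q\mapsto Q^*\otimes W$.
\end{para}

\begin{para}\label{dualizable}\textbf{Dualizable modules.}
Let $R$ be a solid algebra. The modules $R\otimes Q$, $Q\in\PP$, are compact, projective and flat, and $R\otimes P$ is a generator. If $M$ is dualizable, then $\Hom_R(M,-)=\Hom_R(R,M^\vee\otimes_R-)$ preserves colimits. Hence $M$ is projective, and is a retract of $R\otimes P$.
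\end{para}

\begin{lemma}\label{split}
Let $\A$ be pre-Tannakian, $R$ a solid algebra and $T:\A\to R\Mod$ a right exact tensor functor. Then $T$ takes short exact sequences to split short exact sequences. If $R\ne0$, then $T$ is faithful.
\end{lemma}

\begin{proof}
Let $0\to X\to Y\to Z\to0$ be exact. The epimorphism $TY\to TZ$ splits, by \ref{dualizable}. So does $(TY)^\vee\to(TX)^\vee$, hence $TX\to TY$ is a split monomorphism. If $X\neq0$ then $\one\to X\otimes X^\vee$ is a monomorphism, so $R$ embeds in $TX\otimes_R TX^\vee$. An exact functor which kills no non-zero object is faithful.
\end{proof}

When $R\neq0$ we call such a $T$ a \emph{solid fiber functor}.

\section{Change of base}\label{sec:base}

\begin{para}\label{contexts}\textbf{The two contexts.}
We treat two situations together.
\begin{itemize}
\item In the \emph{additive context}, $\V$ is any cosmos, $\A$ is any rigid category, and $\hA$ is the category of all functors $\A\to\V$.
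\item In the \emph{exact context}, $k$ is perfect, $\V=\Sol$, $\A$ is pre-Tannakian, and $\hA$ is the category of left exact functors $\A\to\Sol$.
\end{itemize}
In the first case $\hA$ is a cosmos under Day convolution. In the second, the left exact functors form a reflective subcategory of all functors. It is an exponential ideal, since the internal hom $[F,G](Z)=\int_Y[F(Y),G(Y\otimes Z)]$ is left exact in $Z$ when $G$ is. So $\hA$ is again a cosmos, by Day's reflection theorem \cite{Day}. In both cases, the algebras in $\hA$ are the lax symmetric monoidal functors belonging to $\hA$.

We regard $X\in\A$ and $M\in\V$ as objects of $\hA$ through the tensor functors
\[
X\mapsto\Hom(\one,X\otimes-)\otimes\one_\V,\qquad M\mapsto\Hom(\one,-)\otimes M .
\]
The second has the right adjoint $\Gamma(F)=F(\one)$. The Yoneda lemma gives
\begin{equation}\label{formulas}
(X\otimes F)(Y)=F(X\otimes Y),\qquad (M\otimes F)(Y)=M\otimes F(Y),\qquad F=\int^{X}X^\vee\otimes F(X).
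\end{equation}
These formulas remain valid in the exact context, because the functors involved are already left exact.
\end{para}

For an algebra $B$ in $\hA$, put $R=\Gamma(B)$ and $T_B(X)=B(X)=\Gamma(X\otimes B)$. This is a lax monoidal functor $\A\to R\Mod$.

\begin{definition}
$B$ is a \emph{fiber algebra} if $T_B$ is a tensor functor and, in the exact context, is exact.
\end{definition}

Every tensor functor $T:\A\to R\Mod$ (exact, in the exact context) is of the form $T_B$: take for $B$ the functor $T$ itself, seen as a lax monoidal functor to $\V$.

\begin{proposition}\label{hopfmodule}
If $B$ is a fiber algebra, then $\Gamma:B\Mod\to R\Mod$ is a tensor equivalence.
\end{proposition}

\begin{proof}
Write $T=T_B$. A $B$-module is an object $F\in\hA$ with a natural, associative and unital action $T(X)\otimes F(Y)\to F(X\otimes Y)$. By the triangular identities, the action map $T(X)\otimes_RF(\one)\to F(X)$ has the inverse
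\[
F(X)\to T(X)\otimes_RT(X^\vee)\otimes_RF(X)\to T(X)\otimes_RF(X^\vee\otimes X)\to T(X)\otimes_RF(\one).
\]
Conversely, an $R$-module $N$ gives the $B$-module $T(-)\otimes_RN$. In the exact context this functor is left exact, by Lemma \ref{split}. So $\Gamma$ is an equivalence. Its inverse is its left adjoint $B\otimes_R-$, which is a tensor functor.
\end{proof}

\begin{proposition}\label{criterion}
Let $P\in\V$, and let $B$ be an algebra such that every $X\otimes B$, $X\in\A$, is a retract of the $B$-module $P\otimes B$. In the exact context, assume also that $f\otimes B$ has a section for every epimorphism $f$ of $\A$. Then $B$ is a fiber algebra.
\end{proposition}

\begin{proof}
The natural map $\Gamma(F)\otimes_R\Gamma(F')\to\Gamma(F\otimes_BF')$ is invertible for $F=P\otimes B$, by \eqref{formulas}. So it is invertible for $F=X\otimes B$, and $T_B$ is a tensor functor. In the exact context $T_B$ is left exact by definition, and preserves epimorphisms by hypothesis.
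\end{proof}

\begin{para}\textbf{The case $\V=\Sol$.}
Let $\D$ be $\Fun(\A,\Vect)$ in the additive context. In the exact context let $\D$ be the category of left exact functors $\A\to\Vect$, which duality identifies with $\Ind\A$. Exchanging the variables gives
\[
\hA=\Fun(\PP^{op},\D).
\]
So $\hA$ is a Grothendieck category, generated by the objects $X\otimes P$. Kernels and filtered colimits can be computed pointwise on $\A$, and $\one$ is compact. The assignment $G\mapsto(Q\mapsto Q^*\otimes G)$ is a fully faithful, exact, cocontinuous tensor functor $\D\to\hA$. We call the objects of its image \emph{discrete}.
\end{para}

\begin{lemma}\label{discrete}
Let $\V=\Sol$. Subobjects of discrete objects are discrete. If $\A$ is additive and idempotent complete, every dualizable object of $\hA$ lies in $\A$.
\end{lemma}

\begin{proof}
Let $F\subset G$ with $G$ discrete. Then $G(k^I)$ is a direct sum of copies of $G(k)$, whose injections and projections are induced by arrows of $\PP$. They all preserve $F$, so $F(k^I)$ is the corresponding direct sum of copies of $F(k)$.

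Now let $F$ be dualizable. It is compact because $\one$ is, so it is a quotient of some $X\otimes P$. Then $F^\vee$ is a subobject of $[X\otimes P,\one]=X^\vee\otimes P^*$, where $P^*$ is an ordinary vector space. So $F^\vee$ is discrete, and by symmetry so is $F$. Thus $F$ is dualizable in $\D$. In the exact context it is a compact object of $\Ind\A$. In the additive context it is a compact projective functor. In both cases it lies in $\A$.
\end{proof}

\begin{lemma}\label{flat}
In the exact context, every object of $\hA$ is flat. For every non-zero algebra $B$, the unit $\one\to B$ is a monomorphism and $B\otimes-$ is exact and faithful.
\end{lemma}

\begin{proof}
By \eqref{formulas}, the objects $X\otimes M$ with $X\in\A$, $M\in\Sol$ are flat. So every object is a quotient of a flat one, and the usual argument with $\mathrm{Tor}$ shows that flat objects are closed under extensions. They are also closed under sums, retracts and filtered colimits.

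Let $F:\PP^{op}\to\Ind\A$. The socle filtration of the values of $F$ is functorial and exhaustive. Its successive quotients are direct sums of functors $G$ whose values are sums of copies of one simple object $X$. Such a $G$ equals $X\otimes_{\End(X)}M$, where $M(Q)=\Hom(X,G(Q))$. Since $k$ is perfect, $\End(X)$ is a separable $k$-algebra, so $G$ is a retract of $X\otimes M$. Hence $F$ is flat.

By Lemma \ref{discrete}, $\one$ is simple in $\hA$. So $\one\to B$ is a monomorphism if $B\ne0$, and then so is every $F\to B\otimes F$.
\end{proof}

\section{Generic enumerations}\label{sec:enum}

In this section we fix a tensor of infinite rank $\xi:\one\to P\otimes P'$ in $\V$.

\begin{para}\label{Bf}\textbf{The algebra $B_f$.}
Given $f:Y\to X$ in $\A$, put
\[
U=Y^\vee,\qquad U'=X,\qquad Z=X^\vee\otimes X,\qquad \varphi=f^\vee\otimes X:Z\to U\otimes U',
\]
and let $\varepsilon:Z\to\one$ be the evaluation. Let $\mathsf S=\Sym\big((U\otimes P)\oplus(U'\otimes P')\big)$ in $\hA$, with its canonical arrows $u:U\otimes P\to\mathsf S$ and $v:U'\otimes P'\to\mathsf S$. Let $q$ be the composite
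\[
Z\xrightarrow{\ \varphi\otimes\xi\ }U\otimes U'\otimes P\otimes P'\cong(U\otimes P)\otimes(U'\otimes P')\xrightarrow{\ u\cdot v\ }\mathsf S .
\]
We define $B_f=\mathsf S/(q-\varepsilon)$. Its underlying object is the cokernel of the map $Z\otimes\mathsf S\to\mathsf S$ given by multiplication by $q-\varepsilon$.
\end{para}

\begin{lemma}\label{retract}
For any $B_f$-algebra $B$ there are $B$-linear maps $b:X\otimes B\to P\otimes B$ and $a:P\otimes B\to Y\otimes B$ such that $(f\otimes B)\,a\,b$ is the identity.
\end{lemma}

\begin{proof}
Let $a$ be the transpose of $u:Y^\vee\otimes P\to B$. Let $b$ be the $B$-linear extension of $X\to X\otimes P\otimes P'\to P\otimes B$, given by $\xi$ and $v$. Under the bijection $\End_B(X\otimes B)\cong\Hom(Z,B)$, the composite corresponds to $q$ and the identity corresponds to $\varepsilon$.
\end{proof}

It remains to show that $B_f$ does not collapse. In characteristic zero there is an explicit functional on it. The following lemma, a form of the fact that inclusion matrices have full rank \cite{Go}, takes the place of the choice of an unused index in \cite{JT}.

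\begin{lemma}\label{weights}
There is a function $c$ from the finite subsets of $\NN$ to $\mathbb Q$, non-zero on only finitely many subsets of each size, such that
\[
c(\emptyset)=1,\qquad\sum_{n\notin J}c(J\cup\{n\})=c(J)\quad\text{for all }J .
\]
\end{lemma}

\begin{proof}
Suppose $c$ is defined on the subsets of size $d$. Choose a finite set $\Omega\subset\NN$ with $N>2d$ elements, containing all those on which $c\neq0$. Let $\partial_d$ be the operator from functions on the $(d+1)$-subsets of $\Omega$ to functions on its $d$-subsets given by the left side of the equation. Counting gives
\[
\partial_d\partial_d^{\,t}=\partial_{d-1}^{\,t}\partial_{d-1}+(N-2d)\,\mathrm{id},
\]
with $\partial_{-1}=0$. This is positive definite, so $\partial_d$ is surjective. Take a preimage of $c$ and extend it by zero.
\end{proof}

\begin{proposition}\label{functional}
Let $\operatorname{char}k=0$ and $f=\mathrm{id}_X$. Then the unit $\one\to B_f$ has a retraction in $\hA$.
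\end{proposition}

\begin{proof}
Here $Z=U\otimes U'$. Consider $(U\otimes P)^{\otimes d}\otimes(U'\otimes P')^{\otimes d}$. Let $\langle i,j\rangle_n$ denote the contraction of the $i$-th factor $U\otimes P$ with the $j$-th factor $U'\otimes P'$ by means of $\varepsilon\otimes\lambda_n\otimes\lambda'_n$. Define an arrow to $\one$ by
\[
E_d=\sum_{\sigma\in\SG_d}\ \sum_{\substack{n_1,\dots,n_d\\ \text{distinct}}}c(\{n_1,\dots,n_d\})\ \bigotimes_{i=1}^d\langle i,\sigma(i)\rangle_{n_i}.
\]
The sum is finite, and is invariant under $\SG_d\times\SG_d$. So we obtain $E:\mathsf S\to\one$, equal to $E_d$ in bidegree $(d,d)$ and to zero in all other bidegrees. It satisfies $E(1)=1$.

Insert $q$ in the last pair of factors of $E_{d+1}$. The inserted copy of $\xi$ meets $\lambda_{n_{d+1}}\otimes\lambda'_{n_i}$, where $\sigma(i)=d+1$. The indices are distinct, so the term vanishes unless $i=d+1$. In the remaining terms $\sigma\in\SG_d$, and the last pair contributes $\varepsilon$. Summing over $n_{d+1}$ and using Lemma \ref{weights}, we obtain $\varepsilon\otimes E_d$.

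In the other bidegrees both $E\circ(q\cdot-)$ and $\varepsilon\otimes E$ are zero. Hence these two arrows $Z\otimes\mathsf S\to\one$ are equal, and $E$ factors through $B_f$.
\end{proof}

\section{Sums of many tensors of rank one}\label{sec:purity}

In the exact context we must also treat epimorphisms which do not split, and then no retraction can be expected. We show instead that $B_f\ne0$. We argue with elements in the abelian category $\Ind\A$, in the usual way, allowing passage to epimorphic covers.

Let $H$ be a connected graded commutative bialgebra in $\Ind\A$. The \emph{primitive part} of $H_d$, $d\geq1$, is the intersection of the kernels of the components $\Delta_{i,d-i}:H_d\to H_i\otimes H_{d-i}$ of the coproduct, for $0<i<d$. Let $H\to D$ be a morphism of connected graded algebras. The iterated coproduct makes $D^{\otimes N}$ an $H$-algebra. Applying the augmentation of $D$ to some of the factors gives morphisms of $H$-algebras $D^{\otimes N}\to D^{\otimes N'}$ for $N'\le N$.

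\begin{lemma}\label{purity}
Suppose that $H\to D$ is a monomorphism on the primitive part of each $H_d$. Let $d\geq1$.
\begin{enumerate}
\item $H_d\to D^{\otimes N}$ is a monomorphism for $N\ge d$.
\item For every homogeneous ideal $I\subset H_{>0}$, the map $(H/I)_d\to D^{\otimes N}/I D^{\otimes N}$ is a monomorphism for $N\geq d^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
It is enough to treat $N=d$ in 1, and $N=d^2$ in 2.

1. We use induction on $d$. For $0<i<d$, the composite
\[
H_d\to(D^{\otimes d})_d\to(D^{\otimes i})_i\otimes(D^{\otimes(d-i)})_{d-i}
\]
is $\Delta_{i,d-i}$ followed by a tensor product of two monomorphisms. So the kernel of $H_d\to D^{\otimes d}$ is primitive. It also maps to zero in $D$, hence it is zero.

2. For a connected graded $H$-algebra $M$ and $0\le j<d$, put
\[
W_j(M)=\sum_{i\le j}I_{d-i}M_i\subset M_d,
\]
and let $K_j(M)\subset H_d$ be its inverse image. Thus $W_{d-1}(M)=(IM)_d$, and $K_0(D^{\otimes d})=I_d$ by part 1. We claim that for $M=M'\otimes M''$, with $M'$ a tensor power of $D$ and $M''=D^{\otimes d}$,
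\[
K_j(M)\subset K_{j-1}(M')\qquad(1\le j<d).
\]
Applying this $d-1$ times gives $K_{d-1}(D^{\otimes d^2})\subset K_0(D^{\otimes d})=I_d$, which is the statement.

Let $r:M\to M'$ be given by the augmentation of $M''$. Put $C=M'/H_{>0}M'$, and let $\bar r:M\to C$ be the map induced by $r$. The projection $M\to C\otimes M''$ is $H$-linear, and $H$ acts on its target through the second factor only. Let $\psi:M_d\to C_j\otimes M''_{d-j}$ be its indicated component. Then:
\begin{itemize}
\item $\psi$ kills $H_{d-i}M_i$ for $i<j$. In particular it kills $W_{j-1}(M)$ and $H_d\cdot1$.
\item On $H_{d-j}\otimes M_j$, multiplication followed by $\psi$ is $h\otimes m\mapsto\bar r(m)\otimes(h\cdot1)$.
\end{itemize}
Let $h\in K_j(M)$, and write $h\cdot1=\mu(t)+w$. Here $\mu$ is multiplication, $t\in I_{d-j}\otimes M_j$ and $w\in W_{j-1}(M)$. By the first item $\psi\mu(t)=0$. By part 1, $I_{d-j}\to M''$ is a monomorphism. So the second item and the exactness of $\otimes$ give $(\mathrm{id}\otimes\bar r)(t)=0$, that is,
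\[
(\mathrm{id}\otimes r)(t)\in I_{d-j}\otimes\sum_{i<j}H_{j-i}M'_i .
\]
Since $I$ is an ideal, $r\mu(t)\in W_{j-1}(M')$. Also $r(w)\in W_{j-1}(M')$. Therefore $h\cdot1=r(h\cdot1)$ lies in $W_{j-1}(M')$, and the claim is proved.
\end{proof}

Give $\Sym Z$ the coproduct for which $Z$ is primitive, and let $\Prim^nZ\subset S^nZ$ be the primitive part. Let $s:S^n(U\otimes U')\to S^nU\otimes S^nU'$ be the canonical projection, the \emph{Segre map}. We consider the following condition on $\A$.

\begin{itemize}
\item[(P)] For every monomorphism $Z\to U\otimes U'$ in $\A$ and every $n\geq1$, the induced map $\Prim^nZ\to S^nU\otimes S^nU'$ is a monomorphism.
\end{itemize}

\begin{proposition}\label{nonzero}
In the exact context, assume \emph{(P)}. Then $B_f\neq0$ for every epimorphism $f:Y\to X$ with $X\ne0$.
\end{proposition}

\begin{proof}
We keep the notation of \ref{Bf}. Note that $\varphi$ is a monomorphism and $\varepsilon$ is an epimorphism.

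Grade $\mathsf S$ by total degree, adjoin a variable $x$ of degree $2$, and form the graded algebra $\mathsf S'=\mathsf S[x]/(q-\varepsilon x)$. Then $B_f=\mathsf S'/(x-1)$. The part of $B_f$ coming from even degrees is the colimit of
\[
\mathsf S'_0\xrightarrow{\,x\,}\mathsf S'_2\xrightarrow{\,x\,}\mathsf S'_4\to\cdots .
\]
Since $\one$ is compact, it suffices to show that $x^d\neq0$ in $\mathsf S'$ for every $d$.

Let $H=\Sym Z$ with $Z$ in degree $2$, and $D=\Sym U\otimes\Sym U'$ with $U,U'$ in degree $1$. The map $H\to D$ induced by $\varphi$ satisfies the hypothesis of Lemma \ref{purity}, by (P). Let $I$ be the kernel of the epimorphism $H\to\one[x]$ induced by $\varepsilon x$.

The projection $P\to k^N$ onto the first $N$ coordinates induces $\mathsf S\to D^{\otimes N}$. It sends $q$ to the sum of the $N$ copies of $\varphi$, which is the structure map $Z\to D^{\otimes N}$ of the $H$-algebra $D^{\otimes N}$. So it induces
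\[
\mathsf S'\to D^{\otimes N}\otimes_H\one[x]=D^{\otimes N}/ID^{\otimes N}.
\]
By Lemma \ref{purity}, the image of $x^d$ is non-zero when $N=(2d)^2$.
\end{proof}

\section{The Frobenius twist}\label{sec:frob}

In this section $\A$ is pre-Tannakian.

\begin{para}\label{frobdef}
Let $\operatorname{char}k=p>0$. The sum of all permutations induces the norm $\nu:S^pX\to X^{\otimes p}$. We define the \emph{Frobenius twist} of $X$ as
\[
\Fr X=\ker\nu\subset S^pX .
\]
For a vector space with basis $e_i$, it has the basis $e_i^p$. The composite $(\nu\otimes\mathrm{id})\,s$ factors through the norm of $X\otimes Y$, and so does $(\mathrm{id}\otimes\nu)\,s$. Hence the Segre map restricts to $s:\Fr(X\otimes Y)\to\Fr X\otimes\Fr Y$. We say that \emph{the Frobenius twist is an exact tensor functor} if the following holds.
\begin{itemize}
\item[(F)] The functor $\Fr$ is exact, and $s:\Fr(X\otimes Y)\to\Fr X\otimes\Fr Y$ is invertible for all $X,Y$.
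\end{itemize}
Step 1 in the proof of Proposition \ref{FimpliesP} shows that under (F), $\Fr$ is the functor $\Fr_+$ of \cite{Co}.
\end{para}

\begin{proposition}\label{necessary}
If $\operatorname{char}k=p$ and $\A$ has a solid fiber functor $T$, then \emph{(F)} holds.
\end{proposition}

\begin{proof}
Define $\Fr_R$ on $R$-modules by the same formula, so that $T\Fr X=\Fr_RTX$. In $\PP$, the object $\Fr(k^I)$ is the product of the lines spanned by the $e_i^p$. Since $R\otimes-$ is exact, $\Fr_R(R\otimes Q)=R\otimes\Fr Q$ for $Q\in\PP$. So for modules $M,M'$ of the form $R\otimes Q$:
\begin{itemize}
\item $\Fr_RM\oplus\Fr_RM'\to\Fr_R(M\oplus M')$ is invertible;
\item $\Fr_R(M\otimes_RM')$ and $\Fr_RM\otimes_R\Fr_RM'$ embed in $S^p_RM\otimes_RS^p_RM'$, with the same image.
\end{itemize}
Both statements pass to retracts, hence to dualizable modules by \ref{dualizable}. By Lemma \ref{split}, $T\Fr$ is therefore exact, and $T(s)$ is invertible. As $T$ is exact and faithful, (F) follows.
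\end{proof}

\begin{proposition}\label{FimpliesP}
If $\operatorname{char}k=0$, or if \emph{(F)} holds, then \emph{(P)} holds.
\end{proposition}

\begin{proof}
For a subgroup $K$ of a finite group $G$ acting on $M$, the transfer on coinvariants is
\[
\tr:M_G\to M_K,\qquad[m]\mapsto\sum_{Kg\in K\backslash G}[gm].
\]
It is transitive in chains of subgroups, and its composite with the projection $M_K\to M_G$ is the index $[G:K]$.

The map $\Delta_{i,n-i}$ on $S^nZ$ is the transfer to $\SG_i\times\SG_{n-i}$. So $\Prim^nZ$ is the intersection of the kernels of the transfers to all intransitive subgroups of $\SG_n$. It is killed by all the $\binom ni$ with $0<i<n$. Hence it is zero unless $n=1$, where (P) is trivial, or $\operatorname{char}k=p$ and $n=p^j$. We assume the latter.

Let $K=K_j\subset\SG_n$ be the iterated wreath product, with $K_0=1$ and $K_j=K_{j-1}\wr\SG_p$. For $W\in\A$ we have $(W^{\otimes n})_K=(S^p)^jW$. This contains $\Fr^jW$, because $\Fr$ is an exact subfunctor of $S^p$. Let $\pi:(S^p)^jW\to S^nW$ be the projection, and $\tau$ the transfer in the opposite direction.

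\smallskip
\emph{Step 1: $\Fr^jW$ is the image of $(W^{\otimes n})^K\to(W^{\otimes n})_K$.}
By (F), $\Fr$ is strong monoidal. So
\[
\one\to\Fr(W\otimes W^\vee)\to\Fr W\otimes\Fr(W^\vee)
\]
is the coevaluation of a duality. Its composite with the inclusion in $S^pW\otimes S^p(W^\vee)$ is the image of the $p$-th tensor power of the coevaluation of $W$. Under $S^p(W^\vee)^\vee=\Gamma^pW$, this corresponds to the canonical map $\Gamma^pW\to S^pW$. That map therefore factors as
\[
\Gamma^pW\twoheadrightarrow\Fr(W^\vee)^\vee\cong\Fr W\hookrightarrow S^pW,
\]
which is the case $j=1$. In general, $(W^{\otimes n})^K=\Gamma^pW'$ with $W'=(W^{\otimes n/p})^{K_{j-1}}$. This maps onto $\Fr W'$. By induction and exactness, $\Fr W'$ maps onto $\Fr(\Fr^{j-1}W)$.

\smallskip
\emph{Step 2: $\pi\tau=\mathrm{id}$, and $\tau\pi$ is the identity on $\Fr^jW$.}
The group $K$ contains a Sylow $p$-subgroup $\Sigma$ of $\SG_n$ together with its normalizer \cite[\S1.1]{Co}. Suppose $\Sigma$ fixes a coset $Kg$ under right multiplication. Then $g\Sigma g^{-1}\subset K$. By Sylow's theorem in $K$, some element of $Kg$ normalizes $\Sigma$, so $Kg=K$. Thus every right $K$-orbit on $K\backslash\SG_n$ other than $\{K\}$ has size divisible by $p$.

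In particular $[\SG_n:K]\equiv1\pmod p$, so $\pi\tau=\mathrm{id}$. If $m$ is $K$-invariant, the term $[gm]$ in $\tau\pi[m]=\sum_{Kg}[gm]$ is constant along right $K$-orbits. So $\tau\pi[m]=[m]$, and Step 1 concludes.

\smallskip
\emph{Step 3: $\tau(\Prim^nW)\subset\Fr^jW$.}
Let $N_j\subset(S^p)^jW$ be the intersection of the kernels of the transfers to the intransitive subgroups of $K_j$. Then $\tau(\Prim^nW)\subset N_j$, and we show $N_j\subset\Fr^jW$ by induction, the case $j=0$ being trivial.

Put $W_1=(S^p)^{j-1}W$. The transfer to the intransitive subgroup $K_{j-1}^{\,p}$ is the norm $S^pW_1\to W_1^{\otimes p}$. So $N_j\subset\Fr W_1$. If $J\subset K_{j-1}$ is intransitive, so is $J\wr\SG_p\subset K_j$, and the transfer to it is $S^p(\tr_J)$. By exactness of $\Fr$,
\[
N_j\subset\bigcap_J\ker\Fr(\tr_J)=\Fr\Big(\bigcap_J\ker\tr_J\Big)=\Fr N_{j-1}\subset\Fr^jW .
\]

\emph{Step 4.}
Let $Z\to U\otimes U'$ be a monomorphism. The Segre maps are projections between coinvariants, so they commute with $\pi$. By Steps 2 and 3, the map in (P) is thus the composite
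\[
\Prim^nZ\xrightarrow{\ \tau\ }\Fr^jZ\to\Fr^j(U\otimes U')\xrightarrow{\ s\ }\Fr^jU\otimes\Fr^jU'\xrightarrow{\ \pi\otimes\pi\ }S^nU\otimes S^nU'.
\]
The first and last arrows are monomorphisms by Step 2, and the middle two by (F).
\end{proof}

\section{The equivalence $\hA=\Cmd(L)$}\label{sec:descent}

We return to the two contexts of \ref{contexts}.

\begin{proposition}\label{descent}
Let $B$ be a fiber algebra, $R=\Gamma(B)$ and $T=T_B$. Assume either that $\one\to B$ has a retraction, or that we are in the exact context and $B\ne0$. Put
\[
L=\End^\vee(T)=\int^{X}T(X)^\vee\otimes T(X).
\]
Then $G=(R,L)$ is an affine groupoid in $\V$, and the lifting of $T$ extends to a tensor equivalence $\hA\simeq\Cmd(L)$. If $\V=\Sol$ and $\A$ is additive and idempotent complete, it restricts to $\A\simeq\Rep(G)$.
\end{proposition}

\begin{proof}
The functor $B\otimes-:\hA\to B\Mod$ is comonadic, by Beck's theorem. In the second case it is exact and faithful, by Lemma \ref{flat}. In the first case the argument is the standard one for split extensions \cite{JT,JaT}. The identity of $\hA$ is a retract of $B\otimes-$, so this functor is conservative. A parallel pair which becomes contractible is a retract of a contractible pair, hence is contractible, and so has an absolute equalizer.

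Thus $\hA$ is the tensor category of descent data for the cosimplicial algebra $B^{\otimes(\bullet+1)}$. Each of its terms is a $B$-algebra. By Proposition \ref{hopfmodule}, its modules are the modules over its image under $\Gamma$, compatibly with extension of scalars. The same proposition gives
\[
\Gamma(B\otimes B\otimes B)=\Gamma(B\otimes B)\otimes_R\Gamma(B\otimes B),
\]
and similarly for more factors. So $(R,\Gamma(B\otimes B))$ is a Hopf algebroid, with antipode given by the symmetry, and the descent data are its comodules.

The functor $\Gamma(B\otimes-)$ preserves colimits, being a left adjoint followed by an equivalence. Applying it to $B=\int^XX^\vee\otimes T(X)$ gives $\Gamma(B\otimes B)=L$.

Finally, a descent datum on a dualizable module induces one on its dual, by transposing the inverse. So $\Rep(G)$ consists of the dualizable objects of $\Cmd(L)$, and Lemma \ref{discrete} applies.
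\end{proof}

\begin{proposition}\label{transitive}
In the exact context, the groupoid $G$ of Proposition \ref{descent} is transitive whenever $B\neq0$.
\end{proposition}

\begin{proof}
Since $k$ is perfect, Deligne's product $\A\boxtimes\A$ is pre-Tannakian \cite[5.17]{De1}. By its universal property, $(X,Y)\mapsto TX\otimes TY$ defines a right exact tensor functor $T_2:\A\boxtimes\A\to(R\otimes R)\Mod$. Its cocontinuous extension to ind-objects sends $\Lambda=\int^XX^\vee\boxtimes X$ to $L$.

The canonical map $\one\to\Lambda$ is non-zero, because it acquires a retraction, given by evaluation, after applying $\otimes:\A\boxtimes\A\to\A$. So it is a monomorphism, and $\Lambda$ is the filtered union of subobjects $\Lambda_i\in\A\boxtimes\A$ containing $\one$. By \ref{dualizable} and Lemma \ref{split}, each $R\otimes R\to T_2\Lambda_i$ is a split monomorphism into a flat module. Their colimit $L$ is therefore faithfully flat.
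\end{proof}

\begin{proposition}\label{converse}
Let $G=(R,L)$ be a transitive affine solid groupoid. Then $\Rep(G)$ is closed under cokernels in $\Cmd(L)$. In particular the forgetful functor $\Rep(G)\to R\Mod$ is right exact.
\end{proposition}

\begin{proof}
Let $d_0,d_1:R\to L$ be the two structure maps. They are faithfully flat, since $k$ is simple in $\Sol$ and so $R\to R\otimes R$ is faithfully flat. A comodule $M$ satisfies $d_0^*M\cong d_1^*M$. For an $R$-module $N$ this gives
\[
d_0^*(N\otimes_RM)\cong d_0^*N\otimes_Ld_1^*M=(N\otimes M)\otimes_{R\otimes R}L,
\]
which is exact in $N$. So every comodule is flat over $R$.

Let $M$ be the cokernel of $M_1\to M_0$ in $\Cmd(L)$, with $M_0,M_1$ dualizable. Since $M$ is flat,
\[
[M,M]=\ker(M_0^\vee\otimes_RM\to M_1^\vee\otimes_RM)=[M,R]\otimes_RM,
\]
where the brackets are internal homs of $R$-modules. Hence $M$ is dualizable.
\end{proof}

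\section{The main theorems}\label{sec:main}

\begin{theorem}\label{thm:cosmos}
Let $\operatorname{char}k=0$, and let $\V$ be a cosmos containing a tensor of infinite rank. For every rigid category $\A$ there are a commutative algebra $R$ in $\V$ and a faithful tensor functor $T:\A\to R\Mod$ whose lifting extends to a tensor equivalence
\[
\Fun(\A,\V)\simeq\Cmd(\End^\vee(T)).
\]
\end{theorem}

\begin{proof}
In the additive context, let $B$ be the tensor product of the algebras $B_{\mathrm{id}_X}$, for $X$ in a skeleton of $\A$. That is, $B$ is the filtered colimit of their finite tensor products. The retractions of Proposition \ref{functional} give compatible retractions on these finite products, hence a retraction of $\one\to B$.

By Lemma \ref{retract} and Proposition \ref{criterion}, $B$ is a fiber algebra, and Proposition \ref{descent} applies. The functor $\A\to\hA$ is faithful because $\V\ne0$, and $B\otimes-$ is faithful because the unit splits. So $T$ is faithful.
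\end{proof}

\begin{theorem}\label{thm:additive}
Let $\operatorname{char}k=0$. A symmetric monoidal $k$-linear category is tensor equivalent to $\Rep(G)$ for some affine solid groupoid $G$ if and only if it is essentially small, additive, idempotent complete and rigid.
\end{theorem}

\begin{proof}
The category $\Rep(G)$ is additive and idempotent complete, it has duals, and it is essentially small by \ref{dualizable}. For the converse, take $\V=\Sol$ in Theorem \ref{thm:cosmos} and use the last assertion of Proposition \ref{descent}.
\end{proof}

\begin{theorem}[Recognition]\label{thm:recognition}
Let $\A$ be pre-Tannakian over a perfect field, and let $T:\A\to R\Mod$ be a solid fiber functor. Then $G=(R,\End^\vee(T))$ is a transitive affine solid groupoid, and the lifting $\widetilde T:\A\to\Rep(G)$ is a tensor equivalence. Any two solid fiber functors become isomorphic over a non-zero solid algebra.
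\end{theorem}

\begin{proof}
We have $T=T_B$ for a non-zero fiber algebra $B$, so Propositions \ref{descent} and \ref{transitive} apply. If $T'=T_{B'}$ is another solid fiber functor, then $B\otimes B'\neq0$ by Lemma \ref{flat}. By Proposition \ref{hopfmodule}, both functors become $T_{B\otimes B'}$ after extending scalars to $\Gamma(B\otimes B')\neq0$.
\end{proof}

\begin{theorem}[Existence]\label{thm:existence}
For a pre-Tannakian category $\A$ over a perfect field $k$, the following are equivalent.
\begin{enumerate}
\item $\A$ has a solid fiber functor.
\item $\A$ is tensor equivalent to $\Rep(G)$ for a transitive affine solid groupoid $G$.
\item Either $\operatorname{char}k=0$, or the Frobenius twist of $\A$ is an exact tensor functor.
\end{enumerate}
\end{theorem}

\begin{proof}
The implication $1\Rightarrow2$ is Theorem \ref{thm:recognition}. The implication $2\Rightarrow1$ is Proposition \ref{converse}, and $1\Rightarrow3$ is Proposition \ref{necessary}.

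Assume 3, and work in the exact context. By Propositions \ref{FimpliesP} and \ref{nonzero}, $B_f\ne0$ for every epimorphism $f$ with non-zero target. Let $B$ be the tensor product of these algebras, for $f$ in a skeleton of $\A$. The finite tensor products are non-zero by Lemma \ref{flat}, and so is $B$, because $\one$ is compact. By Lemma \ref{retract} and Proposition \ref{criterion}, $B$ is a fiber algebra. Its unit is non-zero, so $\Gamma(B)\neq0$ and $T_B$ is a solid fiber functor.
\end{proof}

\begin{para}\textbf{Examples.}
In characteristic zero, Theorem \ref{thm:existence} applies to super vector spaces, to the abelian categories $\Rep(S_t)$ and $\Rep(GL_t)$, and to all the pre-Tannakian categories of \cite{HS}. In particular, every $t\in k$ is the dimension of a dualizable module over some non-zero commutative solid algebra. The example in the Introduction is $B_{\mathrm{id}_X}$ for the odd line $X$. Over $\mathbb C$, Theorem \ref{thm:cosmos} also realizes these categories faithfully as modules over commutative complete bornological algebras.

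In characteristic $p$, condition (F) holds for Tannakian categories, and it is inherited by ultraproducts and by tensor subcategories. So every pre-Tannakian tensor subcategory of an ultraproduct of Tannakian categories over perfect fields of characteristic $p$ has a solid fiber functor, whatever its growth.

On the other hand, (F) fails for super vector spaces when $p$ is odd: the odd line $X$ has $\Fr X=0$, while $\Fr(X\otimes X)=\one$. In terms of the example of the Introduction, $(\sum u_nv_n)^p=\sum(u_nv_n)^p=0$.
\end{para}

\begin{para}\textbf{Beyond condition (F).}
Theorem \ref{thm:existence} removes the finite rank hypothesis from Deligne's theorem. One may ask whether the growth hypothesis can be removed from the theorem of \cite{CEO} in the same way. Lemma \ref{purity} is available for this purpose, but we have not established the corresponding form of condition (P).
\end{para}

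\begin{question}
Let $k$ be algebraically closed of characteristic $p$. Which Frobenius exact pre-Tannakian categories admit an exact tensor functor to modules over a non-zero commutative algebra in $\Fun(\PP^{op},\Ind\mathrm{Ver}_p)$? Do all of them?
\end{question}

\end{document}
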